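# The classification of real variations of stability on K3 categories

Claude

*Autonomous unpublished manuscript*

**Abstract.** For an arbitrary finite connected graph, we classify the real variations of stability conditions with linear central charge on the associated 2-Calabi–Yau category. They are parametrised by the interior of the Tits cone, and they exist exactly in the directions of Lewis's real flows. In each such direction they form a torsor under the pure braid group, extended by even shifts outside finite type. The main step is that all hearts of finite length lie in one braid orbit, up to shift. The same method shows that every spherical object is a braid translate of a vertex simple.

## 1. Introduction

A real variation of stability conditions, in the sense of Anno, Bezrukavnikov and Mirković [ABM], has two ingredients:

1. a central charge, defined on a space that hyperplanes cut into alcoves;
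2. a heart of a bounded t-structure for each alcove.

The charge must be positive on the heart. When a wall is crossed upwards, the objects whose charge vanishes there must be shifted.

Let $\mathcal C$ be the K3 category of a graph $\Gamma$, with standard heart $\mathcal A$. Lewis [Le] singled out certain notions of "upwards", called *real flows*. He proved that if $\Gamma$ is affine or hyperbolic without loops, then every real flow carries a real variation on $\mathcal C$. This leaves open which other graphs, which other directions and which other hearts can occur. We answer all three questions.

### 1.1. Main results

Write $W$, $\mathrm{Br}$ and $\mathrm{PBr}$ for the Weyl, braid and pure braid groups of $\Gamma$. In place of the affine or hyperbolic level of [Le], we use the interior $\mathcal U$ of the Tits cone. Its alcoves are the chambers $wC$, and the central charge is the inclusion of $\mathcal U$ into $K(\mathcal C)^*_{\mathbb R}$. A real flow determines a lift $F_w\in\mathrm{Br}$ of each $w\in W$.

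**Theorem 1.1** (5.2, 5.3). *Let $\Gamma$ be any finite connected graph, with loops and multiple edges allowed.*

1. *A direction on $\mathcal U$ carries a real variation of stability on $\mathcal C$ if and only if it is a real flow.*
2. *The real variations in the direction of a real flow are exactly the assignments*
$$wC\longmapsto gF_w\mathcal A[2n],\qquad g\in\mathrm{PBr},\ n\in\mathbb Z,$$
*where $n=0$ in finite type. The pair $(g,n)$ is unique.*
3. *If $\Gamma$ has at least two vertices, every connected open subset of $K(\mathcal C)^*_{\mathbb R}$ that parametrises a real variation lies in $\mathcal U$ or in $-\mathcal U$.*

Lewis's theorem is the existence statement with $(g,n)=(1,0)$ in affine and hyperbolic type. The difficulty in Theorem 1.1 is to exclude exotic hearts, which we do as follows.

**Theorem 1.2** (4.4, 4.5, 4.10). *Let $\Gamma$ be any finite connected graph.*

1. *If $E\in\mathcal C$ has no negative self-extensions and $\operatorname{End}E=\mathbb C$, then $gE$ is a shifted module for some $g\in\mathrm{Br}$.*
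2. *Every heart of finite length is $g\mathcal A[n]$ for some $g\in\mathrm{Br}$ and $n\in\mathbb Z$.*
3. *If $g\mathcal A=\mathcal A$, then $g=1$.*

**Corollary 1.3** (5.4, 5.5). *Every spherical object of $\mathcal C$ is a braid translate of a vertex simple. If $\Gamma$ is an extended ADE graph, the Bridgeland stability manifold of $\mathcal C$ is connected.*

In finite type, Theorem 1.2(1) and (2) are due to Hara–Wemyss [HW1], spherical objects were also classified by Bapat–Deopurkar–Licata [BDL], and (3) goes back to Brav–Thomas [BT]. In affine type $A$, spherical objects and connectedness are treated in [IU, IUU]. See [HW2] for a survey. To our knowledge, (1), (2) and Corollary 1.3 are new in affine types $D$ and $E$, and (1), (2) and the classification of spherical objects are new for general wild graphs.

The method is adapted from OpenAI's preprints on the $K(\pi,1)$ conjecture and on parabolic intersections [O1, O2]. The following ideas come from there:

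- replacing a dimension vector by its harmonic extension;
- comparing that extension with dimension vectors of subobjects;
- isolating a top layer by clearing the lower ones;
- lowering paths of cosets.

Those papers study the braid orbit of a framing projective. Our Proposition 4.3 applies to an arbitrary semibrick, not assumed to lie in any known orbit, and this is what gives transitivity. Faithfulness of a framed action is already in [O2], so Theorem 1.2(3) should be seen as a variant of their result. We prove it directly in the form we need, and use no theorem of [O1, O2].

We do not treat nonlinear central charges, and we do not prove connectedness of the stability manifold in wild type.

### 1.2. Structure of the paper

In §2 we fix the Coxeter and homological background. In §3 we lift real flows to the braid group and analyse a single wall. Theorem 1.2 is proved in §4, and the classification follows in §5.

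### 1.3. Notation and conventions

The base field is $\mathbb C$. A *heart* is the heart of a bounded t-structure; recall that nested hearts are equal. A *module* is an object of $\mathcal A$. The symbols $H^d$, $\tau_{\le d}$ and $\mathcal C^{[a,b]}$ refer to the standard t-structure. We write $X\perp Y$ if $\operatorname{Hom}(X,Y[k])=0$ for all $k$. Vectors are compared coordinatewise, and $|x|=\sum_i x_i$.

## 2. Background

### 2.1. Coxeter framework

Let $I$ be the vertex set of $\Gamma$, and $I_0$ the set of vertices without loops. Let $a_{ij}$ be the number of arrows $i\to j$ in the doubled quiver. Give $\mathbb R^I$ the basis $\alpha_i$ and the form $(\alpha_i,\alpha_j)=2\delta_{ij}-a_{ij}$. The groups $W$ and $\mathrm{Br}$ have generators $s_i$ and $\sigma_i$ for $i\in I_0$, and $\mathrm{PBr}$ is the kernel of the map $g\mapsto\bar g$ from $\mathrm{Br}$ to $W$. The positive lift of a reduced expression for $w$ is denoted $\sigma_w$.

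For $T\subseteq I_0$, let $W_T$ and $\mathrm{Br}_T$ be the subgroups generated by $T$. By [vdL], $\mathrm{Br}_T$ is the braid group of the subgraph $T$. A subset $T\subseteq I$ has *finite type* if the form is positive definite on $\mathbb R^T$. Then $T\subseteq I_0$, the group $W_T$ has a longest element $w_T$, and the Cartan matrix $C_T$ has a nonnegative inverse. The Perron–Frobenius theorem gives two further facts.

- **(P1)** Let $K\subseteq I$ be connected and $0\le x\in\mathbb R^K$. If the numbers $(x,\alpha_i)$, $i\in K$, are nonnegative and not all zero, then $K$ has finite type.
- **(P2)** If $\Gamma$ is not of finite type, there is $\delta\in\mathbb R^I_{>0}$ with $(\delta,\alpha_i)\le0$ for all $i$. By induction on length, $w\delta\ge\delta$ for all $w\in W$.

Put $\Theta=(\mathbb R^I)^*$ and $C=\{\theta:\theta(\alpha_i)>0\text{ for all }i\in I\}$. The Tits cone is $\mathsf{TC}=\bigcup_w w\overline C$. Its interior $\mathcal U$ is convex, and consists of the translates of those $\theta\in\overline C$ whose set of zero coordinates has finite type. The real root hyperplanes are locally finite in $\mathcal U$, and the alcoves $wC$ are in bijection with $W$.

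Without loops this is standard [Ka, §3.12]. With loops, one intersects the Tits cone of $I_0$ with the half-spaces $\theta(w\alpha_j)\ge0$ for $j\notin I_0$. Outside finite type, (P2) gives
$$\theta(\delta)>0\quad\text{for all }0\ne\theta\in\mathsf{TC}.\tag{2.1}$$

### 2.2. Homological framework

If $\Gamma$ is not of finite type, let $\mathcal C$ be the bounded derived category of modules over its preprojective algebra with finite-dimensional nilpotent cohomology. In finite type, let $\mathcal C$ be the subcategory supported on $\Gamma$ in the category of the extended graph.

In all cases $\mathcal C$ is Ext-finite and 2-Calabi–Yau [Ke, CK], so $\perp$ is symmetric. The heart $\mathcal A$ has finite length, with simples $S_i$ satisfying $\dim\operatorname{Ext}^1(S_i,S_j)=a_{ij}$. We identify $K(\mathcal C)=\mathbb Z^I$. For modules $M,N$, extensions vanish above degree two, and
$$([M],[N])=\dim\operatorname{Hom}(M,N)+\dim\operatorname{Hom}(N,M)-\dim\operatorname{Ext}^1(M,N).\tag{2.2}$$
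Let $\mathcal A_T$ be the Serre subcategory generated by the $S_i$ with $i\in T$.

The braid group acts by spherical twists [ST],
$$\sigma_iX=\operatorname{Cone}\big(\operatorname{RHom}(S_i,X)\otimes S_i\to X\big).$$
These are the mutation functors of [Le], and they lift the action of $W$ on $K(\mathcal C)$. The defining triangle gives the following.

- **(T1)** We have $\sigma_iS_i=S_i[-1]$. If $M$ is a module, then $\sigma_iM\in\mathcal C^{[0,1]}$ and $H^1(\sigma_iM)=\operatorname{Hom}(M,S_i)^*\otimes S_i$.
- **(T2)** If $g\in\mathrm{Br}_T$, then $H^d(gX)$ and $H^d(X)$ are linked by a chain of maps with kernels and cokernels in $\mathcal A_T$. If moreover $X\perp\mathcal A_T$, then $gX\cong X$.

We include a proof of the following standard lemma; compare [BKT]. We call $w\in W_T$ *adapted* to $\xi\in(\mathbb R^T)^*$ if $\xi(w\alpha_i)\ge0$ for all $i\in T$. If $T$ has finite type, every $\xi$ has an adapted element.

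**Lemma 2.1.** *Let $T\subseteq I_0$, let $w\in W_T$, and let $M$ be a module.*

1. *We have $\sigma_w\mathcal A\subset\mathcal C^{[0,1]}$ and $\sigma_w^{-1}\mathcal A\subset\mathcal C^{[-1,0]}$. Each $\sigma_w^{\pm1}S_i$ is a shifted module, and is a module exactly when its class is positive.*
2. *There is a submodule $N_w\subseteq M$ in $\mathcal A_T$ with $H^0(\sigma_w^{-1}M)=\sigma_w^{-1}(M/N_w)$. If $w$ is adapted to $\xi$, then $N_w$ minimises $\xi([N])$ among submodules $N\subseteq M$ in $\mathcal A_T$.*
3. *If $M$ has no nonzero submodule in $\mathcal A_T$, then $\sigma_w^{-1}M$ is a module. If it has no nonzero quotient in $\mathcal A_T$, then $\sigma_wM$ is a module.*
4. *If $T$ has finite type, then $\sigma_{w_T}^{-1}\mathcal A_T\subseteq\mathcal A[1]$.*

*Proof.* A heart contained in $\mathcal C^{[0,1]}$ or $\mathcal C^{[-1,0]}$ is a tilt of $\mathcal A$ at a torsion pair [HRS], so its simples are shifted modules.

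Suppose that $\sigma_w\mathcal A\subset\mathcal C^{[0,1]}$ and $\ell(ws_i)>\ell(w)$. Then $w\alpha_i>0$, so $\sigma_wS_i$ is a module. The simples of $\sigma_w\sigma_i\mathcal A$ are $\sigma_wS_i[-1]$ and extensions of $\sigma_wS_j$ with copies of $\sigma_wS_i$. They all lie in $\mathcal C^{[0,1]}$. Hence, by induction, every $\sigma_w\mathcal A$ is the tilt at the torsion pair
$$(\mathcal A\cap\sigma_w\mathcal A[1],\ \mathcal A\cap\sigma_w\mathcal A),$$
and (1) follows.

By (T2), the torsion class lies in $\mathcal A_T$. Let $N_w$ be the torsion part of $M$. If $w$ is adapted to $\xi$, then $\xi\le0$ on torsion modules and $\xi\ge0$ on torsion-free modules in $\mathcal A_T$. Since $N/(N\cap N_w)$ is torsion-free and $N_w/(N\cap N_w)$ is torsion, we get $\xi([N])\ge\xi([N_w])$. This proves (2) and the first half of (3). The second half is dual.

For (4), a torsion-free module in $\mathcal A_T$ has class in $\mathbb N^T\cap w_T\mathbb N^T=0$. ∎

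### 2.3. Real variations

Let $\Omega\subseteq\Theta$ be open, with a locally finite hyperplane arrangement. A *direction* declares one alcove in each adjacent pair to be above the other, written $A'\succ A$. Our central charge is the inclusion $\Omega\subseteq\Theta$. A nonzero linear function cannot vanish to order two, so the definition of [ABM, Le] takes the following form.

**Definition 2.2.** A *real variation of stability* assigns a heart to each alcove, subject to two conditions.

- **(RV1)** If $\mathcal B$ is assigned to $A$, then $\theta([X])>0$ for all $\theta\in A$ and $0\ne X\in\mathcal B$.
- **(RV2)** Let $A'\succ A$ be adjacent across $H$, with hearts $\mathcal B'$ and $\mathcal B$. Write $\mathcal B_H\subseteq\mathcal B$ and $\mathcal B'_H\subseteq\mathcal B'$ for the objects whose class vanishes on $H$. Write $\mathcal C_H$ for the objects with $\mathcal B$-cohomology in $\mathcal B_H$. Then
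$$\mathcal B'_H=\mathcal B'\cap\mathcal C_H=\mathcal B_H[1],$$
and $\mathcal B$ and $\mathcal B'$ have the same essential image in $\mathcal C/\mathcal C_H$.

Unless stated otherwise, $\Omega=\mathcal U$ with its root hyperplanes. For affine and hyperbolic graphs without loops, each ray of $\mathcal U$ meets the level of [Le] once. The two parameter spaces therefore carry the same real variations.

## 3. Real flows and wall-crossing

A *flat* is a codimension two wall in $\mathcal U$. The four or six alcoves around it form a coset $wW_{\{i,j\}}$, where $\{i,j\}$ has finite type.

**Definition 3.1** ([Le]). A direction is a *real flow* if every flat has a unique source alcove and a unique target alcove, and these are opposite.

For example, the weak order on $W$ is a real flow for every graph. The next result is Lewis's characterisation of flows [Le, §3.2], stated in the braid group.

**Proposition 3.2.** *A direction is a real flow if and only if there are elements $F_w\in\mathrm{Br}$, for $w\in W$, such that*
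$$F_1=1,\qquad F_{ws_i}=F_w\sigma_i^{-1}\ \text{ whenever }ws_iC\succ wC.$$
*These elements are unique, and $\overline{F_w}=w$.*

*Proof.* The Cayley graph of $W$ becomes simply connected when its squares and hexagons are filled in. So the $F_w$ exist exactly when the prescribed product around every flat is trivial, and they are then unique. Each product can be computed in $\mathrm{Br}_{\{i,j\}}$.

For a square this group is $\mathbb Z^2$. The product is trivial exactly when opposite walls are crossed in opposite senses, which is the flow condition.

For a hexagon the product is a pure braid $\sigma_i^{\epsilon_1}\sigma_j^{\epsilon_2}\cdots\sigma_j^{\epsilon_6}$ on three strands, with linking numbers $(\epsilon_k+\epsilon_{k+3})/2$. These vanish for eight sign patterns. Six are the rotations of $(+++---)$; they are the flows, and give the trivial braid. The other two alternate, and give conjugates of $(\sigma_i\sigma_j^{-1})^{\pm3}$. These are nontrivial, because $\sigma_i\sigma_j^{-1}$ has trace $3$ in the usual quotient $\mathrm{SL}_2(\mathbb Z)$. ∎

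**Lemma 3.3.** *Let $\mathcal B=g\mathcal A[2n]$ with $\bar g=w$, and let $H$ be the wall between $wC$ and $ws_iC$. Then $\mathcal B'=g\sigma_i^{-1}\mathcal A[2n]$ is the unique heart satisfying (RV2).*

*Proof.* We may assume $g=1$ and $n=0$. Then $\mathcal B_H=\operatorname{add}S_i$ and $\mathcal C_H=\operatorname{thick}S_i$. The functor $\sigma_i^{-1}$ preserves $\mathcal C_H$, sends $S_i$ to $S_i[1]$, and fixes every object up to isomorphism in $\mathcal C/\mathcal C_H$. So (RV2) holds for $\mathcal B'$.

Suppose that it also holds for $\mathcal B''$, and let $X\in\mathcal B''$. In the quotient, $X$ is isomorphic to an object of $\mathcal B'$. Since $\mathcal C_H$ consists of the objects with $\mathcal B'$-cohomology in the Serre subcategory $\operatorname{add}S_i[1]$, we have
$$H^d_{\mathcal B'}(X)\in\operatorname{add}S_i[1]\subseteq\mathcal B''\quad\text{for }d\ne0.$$
If the highest or lowest such cohomology were in nonzero degree on the corresponding side of zero, truncation would give a negative extension between objects of $\mathcal B''$. Thus $X\in\mathcal B'$, and $\mathcal B''=\mathcal B'$. ∎

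## 4. Braid orbits of hearts

### 4.1. Harmonic vectors

Let $T$ have finite type. For $x\in\mathbb R^I$, let $x^T$ be the unique vector in $x+\mathbb R^T$ orthogonal to $\mathbb R^T$. It is fixed by $W_T$ and depends only on the coordinates of $x$ outside $T$. Since $C_T^{-1}\ge0$, it is nonnegative whenever $x$ is.

The vectors $x^T$ with $x\in\mathbb N^I$ have bounded denominators. Hence the pairs $(|x^T|,\#T)$ are well ordered lexicographically. By (T2), $[H^d(gX)]^T$ does not depend on $g\in\mathrm{Br}_T$.

**Lemma 4.1.** *Let $x\ge0$, and put $p=x^T$ and $P=\{j\in I:(p,\alpha_j)>0\}$.*

1. *The set $T\cup P$ has finite type.*
2. *Let $T'\supsetneq T$ have finite type. If $T'\subseteq T\cup P$, then $|x^{T'}|<|p|$. If $T'\cap P=\emptyset$, then $|x^{T'}|\ge|p|$.*
3. *If $T'\subseteq T$, then $x^{T'}=p+\sum_{i\in T\setminus T'}(x_i-p_i)\,\alpha_i^{T'}$, and each $\alpha_i^{T'}$ in this sum is nonnegative and nonzero.*

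*Proof.* Let $K$ be a component of $T\cup P$ that meets $P$. For $i\in K$ we have $(p|_K,\alpha_i)\ge(p,\alpha_i)\ge0$, and the last inequality is strict on $P$. So (P1) gives (1). Part (2) follows from
$$p-x^{T'}=C_{T'}^{-1}\big((p,\alpha_i)\big)_{i\in T'},$$
and (3) is linearity. ∎

For a module $M$ with $p=[M]^T$, define a convex function on $(\mathbb R^T)^*$ by
$$\psi_M(\xi)=\max\{\xi([M/N]-p):N\subseteq M,\ N\in\mathcal A_T\}.$$
This is the support function of a translated face of a Harder–Narasimhan polytope [BKT]. If $w$ is adapted to $\xi$, Lemma 2.1(2) gives
$$\psi_M(\xi)=\sum_{i\in T}\xi(w\alpha_i)\,\big([H^0(\sigma_w^{-1}M)]_i-p_i\big).\tag{4.1}$$
If $E\in\mathcal C^{\le b}$ and $M=H^b(E)$, then $\sigma_w^{-1}E\in\mathcal C^{\le b}$ and $H^b(\sigma_w^{-1}E)=H^0(\sigma_w^{-1}M)$.

### 4.2. Transitivity

We call $E\in\mathcal C$ a *semibrick* if $\operatorname{Hom}(E,E[k])=0$ for $k<0$ and $\operatorname{End}E$ is semisimple. It is *connected* if it is nonzero and is not a direct sum of two nonzero orthogonal objects.

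**Lemma 4.2.** *Let $E\in\mathcal C^{\le b}$ be a semibrick, let $M=H^b(E)$, and let $d<b$. If $M\perp\tau_{<d}E$, then $\operatorname{Hom}(M,H^dE)=\operatorname{Ext}^1(M,H^dE)=0$.*

*Proof.* Let $\eta\colon M\to H^d(E)[e]$ with $e\in\{0,1\}$, and put $k=d-b+e\le0$. By orthogonality, $\eta[-b]$ lifts to $(\tau_{\le d}E)[k]$. Consider the composite
$$f\colon E\to M[-b]\to(\tau_{\le d}E)[k]\to E[k].$$
If $k<0$, then $f=0$. If $k=0$, then $fhf=0$ for all $h\in\operatorname{End}E$, because $\operatorname{Hom}(\tau_{\le d}E,M[-b])=0$. Semisimplicity again gives $f=0$. Therefore the composite
$$E\to M[-b]\xrightarrow{\eta[-b]}H^d(E)[k-d]\to(\tau_{\ge d}E)[k]$$
vanishes. For degree reasons,
$$\operatorname{Hom}\big((\tau_{<b}E)[1],(\tau_{\ge d}E)[k]\big)=0=\operatorname{Hom}\big(M[-b],(\tau_{>d}E)[k-1]\big).$$
The first equality lets us cancel the left arrow, and the second the right arrow. Hence $\eta=0$. ∎

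The next proposition is the key step. It is modelled on the isolated-layer obstruction of [O1], and its Step 1 follows the maximal atom argument of [HW1].

**Proposition 4.3.** *Let $E\in\mathcal C^{[a,b]}$ be a semibrick, let $T$ have finite type, and put $p=[H^bE]^T$. Assume that*

- *(i) $(p,\alpha_j)\le0$ for all $j\in I$;*
- *(ii) $[H^b(gE)]_i>p_i$ for all $i\in T$ and all $g\in\mathrm{Br}_T$ with $gE\in\mathcal C^{[a,b]}$.*

*Then there is $g\in\mathrm{Br}_T$ such that $gE\in\mathcal C^{[a,b]}$ and $H^b(gE)\perp\tau_{<b}(gE)$. In particular, $H^b(gE)[-b]$ splits off as an orthogonal summand.*

*Proof.* The hypotheses persist when $E$ is replaced by $gE\in\mathcal C^{[a,b]}$ with $g\in\mathrm{Br}_T$. By induction on $d$, we arrange that
$$H^k(E)\perp H^b(E)\quad\text{and}\quad H^k(E)\perp\mathcal A_T\qquad\text{for all }k<d.\tag{$*_d$}$$
This is vacuous for $d=a$, and the case $d=b$ is the claim.

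Assume $(*_d)$ with $d<b$, and put $X=\tau_{\ge d}E$. By (T2), $\mathrm{Br}_T$ fixes $\tau_{<d}E$. Suppose that $g\in\mathrm{Br}_T$ satisfies $gX\in\mathcal C^{\ge d}$ and $gE\in\mathcal C^{\le b}$. Then $\tau_{<d}(gE)\cong\tau_{<d}E$ and $\tau_{\ge d}(gE)\cong gX$. Thus $gE\in\mathcal C^{[a,b]}$, and by (T2) it again satisfies $(*_d)$.

*Step 1: we may assume that $H^d(E)$ has no nonzero submodule in $\mathcal A_T$.* Choose $w\in W_T$ of maximal length with $\sigma_wE\in\mathcal C^{\le b}$. By Lemma 2.1(1), the previous paragraph applies to $\sigma_w$. Suppose that $S_i\subseteq H^d(\sigma_wE)$ for some $i\in T$. Then
$$\operatorname{Hom}(\sigma_w^{-1}S_i[-d],X)\ne0,$$
so $\sigma_w^{-1}S_i\notin\mathcal A[1]$. Hence $w^{-1}\alpha_i>0$, that is, $\ell(s_iw)>\ell(w)$.

On the other hand, Lemma 4.2 gives $\operatorname{Hom}(H^b(\sigma_wE),S_i)=0$. So $\sigma_i\sigma_wE\in\mathcal C^{\le b}$ by (T1), contradicting maximality. Replace $E$ by $\sigma_wE$.

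*Step 2: now $(*_{d+1})$ holds.* Put $A=H^d(E)$ and $M=H^b(E)$. By Lemma 2.1(3), $\sigma_w^{-1}A$ is a module for every $w\in W_T$, so $\sigma_w^{-1}E\in\mathcal C^{[a,b]}$. Then (ii) and (4.1) give
$$\psi_M(\xi)>0\quad\text{for all }\xi\ne0.\tag{4.2}$$

Let $N\subseteq M$ be any submodule in $\mathcal A_T$. We have $\operatorname{Hom}(N,A)=0$ by Step 1, and $\operatorname{Ext}^1(M,A)=0$ by Lemma 4.2. Hence $\operatorname{Ext}^1(M/N,A)=0$. From (2.2) and (i) we obtain
$$([M/N],[A])\ \ge\ 0\ \ge\ (p,[A]).\tag{4.3}$$
So the form $\xi=-(\,\cdot\,,[A])$ on $\mathbb R^T$ has $\psi_M(\xi)\le0$. By (4.2), it is zero.

As $[M/N]-p\in\mathbb R^T$, both inequalities in (4.3) are therefore equalities. By (2.2) and Calabi–Yau duality, $M/N\perp A$ for every such $N$. Taking $N=0$ gives $M\perp A$. It follows that every such $N$ is orthogonal to $A$, and hence so is each composition factor of $N$.

Finally, for $i\in T$, apply (4.2) to the $i$-th coordinate function and to its negative. The $i$-th coordinate of $[N]$ is not constant, so $S_i$ is a composition factor of some $N$. Thus $A\perp\mathcal A_T$. ∎

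**Theorem 4.4.** *If $E$ is a connected semibrick, then $gE\in\mathcal A[n]$ for some $g\in\mathrm{Br}$ and $n\in\mathbb Z$.*

*Proof.* Choose $[a,b]$ of minimal length such that $\mathcal C^{[a,b]}$ meets the orbit of $E$. Among all $E'$ in this intersection and all $T$ of finite type, minimise
$$\big(\,|[H^bE']^T|,\ \#T\,\big)$$
lexicographically.

Condition (i) of Proposition 4.3 holds by Lemma 4.1(1) and (2), since otherwise enlarging $T$ would lower the first entry. If (ii) failed at $(g,i)$, then by Lemma 4.1(3) the pair $(gE',T\setminus\{i\})$ would give a smaller value.

So the top cohomology of some $gE'\in\mathcal C^{[a,b]}$ splits off orthogonally. It is nonzero by minimality of $b-a$. Since $E$ is connected, it is all of $gE'$. ∎

**Corollary 4.5.** *Every heart $\mathcal B$ of finite length equals $g\mathcal A[n]$ for some $g\in\mathrm{Br}$ and $n\in\mathbb Z$.*

*Proof.* The classes of the simples of $\mathcal B$ form a basis of $K(\mathcal C)$, so there are finitely many. Their sum $E$ is a semibrick that generates $\mathcal C$. An orthogonal decomposition of $E$ would split $\mathcal C$, and hence would disconnect $\Gamma$. So Theorem 4.4 gives $E\in g\mathcal A[n]$ for some $g$ and $n$. Then $\mathcal B\subseteq g\mathcal A[n]$, and equality follows. ∎

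### 4.3. Freeness

**Lemma 4.6.** *If $\Gamma$ is not of finite type and $g\mathcal A=\mathcal A[n]$, then $n=0$.*

*Proof.* Form $\Gamma^+$ by joining a new vertex $\infty$ to each vertex by one edge. The standard three-term bimodule resolution computes Ext groups between modules supported on $I$ by the same complex for both graphs. So $\mathcal C$ embeds fully faithfully in the category of $\Gamma^+$, compatibly with the twists.

Put $Y=gS_\infty$. Since $g$ permutes the objects $S_j$, $j\in I$, up to the shift $[n]$, the space $\operatorname{Hom}(S_j,Y[m])$ vanishes unless $m=1-n$. Suppose that $n\ne0$. We have
$$\operatorname{Hom}(S_j,Y[1])\hookleftarrow\operatorname{Hom}(S_j,(\tau_{\le0}Y)[1])\twoheadrightarrow\operatorname{Ext}^1(S_j,H^0Y),$$
the surjection because modules have no extensions above degree two. Hence the last space vanishes, and $([H^0Y],\alpha_j)\ge0$ for all $j\in I$.

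By (T2), $[H^0Y]=x+\alpha_\infty$ with $x\in\mathbb N^I$. Thus $(x,\alpha_j)\ge1$ for all $j\in I$, contradicting (P1). ∎

Put $S=\bigoplus_iS_i$, a connected semibrick. For $b\ge0$, let
$$G_b=\{g\in\mathrm{Br}:gS\in\mathcal C^{\le b}\}.$$
Connectedness of subsets of $\mathrm{Br}$ refers to the graph with edges between $g$ and $\sigma_ig$. If $g\in G_b$, then $\sigma_i^{-1}g\in G_b$. By (T1), $\sigma_ig\in G_b$ exactly when $\operatorname{Hom}(H^b(gS),S_i)=0$. So Lemma 2.1(3) gives
$$g,\ \sigma_ig,\ \sigma_jg\in G_b\quad\Longrightarrow\quad\sigma_wg\in G_b\ \text{ for all }w\in W_{\{i,j\}}.\tag{4.4}$$

For $T$ of finite type, order each coset $\mathrm{Br}_Tg$ by declaring $h\le qh$ for positive braids $q\in\mathrm{Br}_T$. We use three facts from [BS]. Any two elements have common upper and lower bounds. Intervals are finite. A positive braid right-divisible by $\sigma_i$ and $\sigma_j$ is right-divisible by $\sigma_{w_{\{i,j\}}}$.

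**Lemma 4.7.** *The set $L=\mathrm{Br}_Tg\cap G_b$ is closed downwards and connected. Any two of its elements have a common upper bound in $L$.*

*Proof.* Downward closure was noted above, and common lower bounds then give connectedness. Given $g_1,g_2\in L$, choose common bounds $g_-\le g_1,g_2\le g_+$ in the coset. Consider the moves $h\mapsto\sigma_ih$ within the finite set $L\cap[g_-,g_+]$. Every element is reached from $g_-$. By (4.4) and the third fact above, the moves are locally confluent. Newman's diamond lemma gives a unique maximal element, which is the required bound. ∎

Fix $b\ge1$, and write $M_g=H^b(gS)$ for $g\in G_b$. For $T$ of finite type and $g\in G_b$, the *cell* $v=(T,g)$ is the pair consisting of $T$ and $L_v=\mathrm{Br}_Tg\cap G_b$. Put $p_v=[M_g]^T$, and give $v$ the *weight* $(|p_v|,\#T)$. The cells $(T,g)$ and $(T',g)$ are *adjacent* if $T\subsetneq T'$. Adjacent cells have different weights.

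**Lemma 4.8.** *Let $v=(T,g)$ be a cell such that $p=p_v\ne0$ and $(p,\alpha_j)\le0$ for all $j$. Then $[M_h]_i<p_i$ for some $h\in L_v$ and $i\in T$.*

*Proof.* Suppose not. Choose $h\in L_v$ and $T'\subseteq T$ with $[M_h]^{T'}=p$ and $\#T'$ minimal. By Lemma 4.1(3) and minimality, $[M_{h'}]_i>p_i$ for all $i\in T'$ and $h'\in\mathrm{Br}_{T'}h\cap G_b$.

So Proposition 4.3 applies to $hS$ and $T'$. Since $S$ is connected and $p\ne0$, some braid translate of $S$ lies in $\mathcal A[-b]$. But $(p,p)\le0$, so $\Gamma$ is not of finite type. This contradicts Lemma 4.6. ∎

**Lemma 4.9.** *Let $v=(T,g)$ be a cell with $p=p_v\ne0$. Any two lighter cells adjacent to $v$ are joined by a path of cells lighter than $v$.*

*Proof.* Call two cells *equivalent* if they are joined by such a path. Let $P=\{j:(p,\alpha_j)>0\}$.

*Case 1: $P\ne\emptyset$.* By Lemma 4.1, the cell $v^+=(T\cup P,g)$ is lighter than $v$. Every neighbour of $v$ with smaller vertex set is adjacent to $v^+$. A lighter neighbour $(T',g)$ with $T'\supsetneq T$ has $T'\cap P\ne\emptyset$. It is joined to $v^+$ through the lighter cell $(T\cup(T'\cap P),g)$.

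*Case 2: $P=\emptyset$.* By Lemma 4.1(2), all lighter neighbours have smaller vertex set. For $h\in L_v$ and $i\in T$, put
$$y_i(h)=[M_h]_i-p_i,\qquad\langle h,i\rangle=(T\setminus\{i\},h).$$
The number $y_i(h)$ depends only on the cell $\langle h,i\rangle$. By Lemma 4.1(3), this cell is lighter than $v$ exactly when $y_i(h)\le0$, and every lighter neighbour of $v$ is equal or adjacent to such a cell.

If $y_i(h),y_j(h)\le0$, then $\langle h,i\rangle$ and $\langle h,j\rangle$ are equivalent through $(T\setminus\{i,j\},h)$. If $y_i(h)=0$, then Lemma 4.8 applies to $\langle h,i\rangle$ and makes it equivalent to some $\langle h',j\rangle$ with $y_j(h')<0$. So it suffices to show that all *negative* cells, those $\langle h,i\rangle$ with $y_i(h)<0$, are equivalent.

For $h\in L_v$, consider the open convex set $\mathcal N_h=\{\xi:\psi_{M_h}(\xi)<0\}$. Let $\xi\in\mathcal N_h$, and let $w$ be adapted to $\xi$. By (4.1), there is $i$ with $\xi(w\alpha_i)>0$ for which $\langle\sigma_w^{-1}h,i\rangle$ is negative. Any other adapted $w'$ lies in $wW_{T\setminus\{i\}}$. Then $\sigma_{w'}\in\sigma_w\mathrm{Br}_{T\setminus\{i\}}$, so $w'$ gives the same cell.

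The equivalence class of this cell therefore depends only on $\xi$. It is locally constant, since elements adapted to a nearby form are adapted to $\xi$. So it is a constant $c(h)$ on $\mathcal N_h$. If $\langle h,i\rangle$ is negative, then taking the $i$-th coordinate function and $w=1$ shows that its class is $c(h)$.

By Lemma 4.7, it remains to prove the following claim.

*If $h,\sigma_jh\in L_v$ with $j\in T$, and $\mathcal N_h\ne\emptyset$, then $\mathcal N_{\sigma_jh}\ne\emptyset$ and $c(\sigma_jh)=c(h)$.*

First suppose that $\xi\in\mathcal N_h$ has $\xi(\alpha_j)<0$. Let $Q=M_h/N$ with $N\in\mathcal A_T$, and let $m=\dim\operatorname{Hom}(S_j,Q)$. Since $\sigma_jh\in G_b$, we have $\operatorname{Hom}(Q,S_j)=0$, so $([Q],\alpha_j)\le m$ by (2.2). Hence
$$(s_j\xi)([Q]-p)=\xi([Q]-p)-([Q],\alpha_j)\,\xi(\alpha_j)\le\xi\big([Q/S_j^{\oplus m}]-p\big)<0.$$
Thus $s_j\xi\in\mathcal N_h$. As $\mathcal N_h$ is open, it therefore always contains some $\xi$ with $\xi(\alpha_j)>0$.

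Let $w$ be adapted to such a $\xi$. Then $w^{-1}\alpha_j>0$, so $\sigma_{s_jw}=\sigma_j\sigma_w$. The element $s_jw$ is adapted to $s_j\xi$, and
$$\sigma_{s_jw}^{-1}\,\sigma_jh=\sigma_w^{-1}h.$$
By (4.1), $s_j\xi\in\mathcal N_{\sigma_jh}$, and it yields the same negative cell. This proves the claim. ∎

**Theorem 4.10.** *The set $G_0$ is the monoid $\mathrm{Br}^-$ generated by the $\sigma_i^{-1}$. In particular, $g\mathcal A=\mathcal A$ only if $g=1$.*

*Proof.* We first show that $G_0$ is connected. Any path between two of its elements lies in some $G_b$. Suppose that $b\ge1$. The path gives a path of cells whose ends have $p_v=0$.

Among paths of cells with these ends, minimise first the largest weight and then the number of cells attaining it. By Lemma 4.9, every cell $v=(T,h)$ on a minimal path has $p_v=0$, which means $M_h\in\mathcal A_T$. Then $\sigma_{w_T}^{-1}h\in G_{b-1}$ by Lemma 2.1(4). So $L_v\cap G_{b-1}$ is nonempty, and it is connected by Lemma 4.7. These sets are nested for adjacent cells, so the two elements are joined in $G_{b-1}$. Repeating the argument, they are joined in $G_0$.

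Clearly $\mathrm{Br}^-\subseteq G_0$. It now suffices to show that $g\in\mathrm{Br}^-$ and $\sigma_ig\in G_0$ imply $\sigma_ig\in\mathrm{Br}^-$. As in [BT], we induct on the length of $g$. The case $g=1$ cannot occur, since $\sigma_iS_i=S_i[-1]$.

Choose $j$ with $\sigma_jg\in\mathrm{Br}^-$. We may assume $j\ne i$. By (4.4) and induction, the elements
$$\sigma_jg,\quad\sigma_i\sigma_jg,\quad\sigma_j\sigma_i\sigma_jg,\quad\dots$$
lie in $\mathrm{Br}^-$ for as long as the alternating word is reduced. Their lengths decrease, so $W_{\{i,j\}}$ is finite and $\sigma_{w_{\{i,j\}}}g\in\mathrm{Br}^-$. Writing $\sigma_{w_{\{i,j\}}}=q\sigma_i$ with $q$ positive gives $\sigma_ig\in\mathrm{Br}^-$.

Finally, if $g\mathcal A=\mathcal A$, then both $g$ and $g^{-1}$ lie in $\mathrm{Br}^-$. Comparing exponent sums gives $g=1$. ∎

## 5. Classifying real variations of stability

### 5.1. Preparation

**Lemma 5.1.** *Let $\mathcal B$ be a heart satisfying (RV1) on a nonempty open set $A\subseteq\Theta$. Then $\mathcal B=g\mathcal A[n]$ for a unique pair $(g,n)$, where we require $n=0$ in finite type. Moreover, $A\subseteq(-1)^n\bar gC$.*

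*Proof.* A rational point of $A$ takes values in $\frac1N\mathbb Z_{>0}$ on the nonzero objects of $\mathcal B$, for some $N$. So $\mathcal B$ has finite length, and Corollary 4.5 applies. In finite type, $\mathcal A[1]=\sigma_{w_I}^{-1}\mathcal A$ by Lemma 2.1(4), so the shift can be absorbed into $g$. Uniqueness follows from Lemma 4.6 and Theorem 4.10. The last claim is (RV1) for the simples of $\mathcal B$. ∎

### 5.2. Main result

**Theorem 5.2.** *Let $\Gamma$ be a finite connected graph. A direction on $\mathcal U$ carries a real variation of stability on $\mathcal C$ if and only if it is a real flow. In that case the real variations are exactly*
$$wC\longmapsto gF_w\mathcal A[2n],\qquad g\in\mathrm{PBr},\ n\in\mathbb Z,$$
*with $n=0$ in finite type. Distinct pairs $(g,n)$ give distinct variations.*

*Proof.* Take a real flow, with lifts $F_w$ as in Proposition 3.2. The simples of $gF_w\mathcal A[2n]$ have classes $w\alpha_i$, which gives (RV1). Lemma 3.3 gives (RV2). Distinctness follows from Lemma 5.1.

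Conversely, take a real variation in an arbitrary direction, and apply Lemma 5.1 to $wC$. Outside finite type the shift is even, since $\mathcal U\cap-\mathcal U=\emptyset$ by (2.1). So the heart at $wC$ is $g_w\mathcal A[2n_w]$ with $\overline{g_w}=w$.

If $ws_iC\succ wC$, then Lemma 3.3 and the uniqueness in Lemma 5.1 give
$$n_{ws_i}=n_w,\qquad g_{ws_i}=g_w\sigma_i^{-1}.$$
Thus $n_w$ is constant, and the elements $F_w=g_1^{-1}g_w$ satisfy the recursion of Proposition 3.2. The direction is therefore a real flow, and the variation has the stated form with $g=g_1\in\mathrm{PBr}$. ∎

Neither the parameter space nor the arrangement can be improved.

**Proposition 5.3.** *Suppose that $\#I\ge2$. Let $\Omega\subseteq\Theta$ be connected and open, with a locally finite arrangement whose alcoves carry hearts satisfying (RV1). Then $\Omega\subseteq\mathcal U$ or $\Omega\subseteq-\mathcal U$. Moreover, every real root hyperplane meeting $\Omega$ belongs to the arrangement.*

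*Proof.* By Lemma 5.1, each alcove lies in some $\pm wC$. So a root hyperplane meets no alcove, and the last claim follows by local finiteness. Local finiteness also shows that each point of $\Omega$ lies in the closure of an alcove. Hence $\Omega\subseteq\mathsf{TC}\cup-\mathsf{TC}$.

In finite type, $\mathcal U=\Theta$. Otherwise, (2.1) shows that $\Omega$ meets the hyperplane $\theta(\delta)=0$ at most in the origin. As $\Omega$ is open and $\#I\ge2$, it misses this hyperplane altogether. Being connected and open, it lies in the interior of $\mathsf{TC}$ or of $-\mathsf{TC}$. ∎

The hypothesis $\#I\ge2$ is needed. For one vertex with loops, placing $\mathcal A$ on $\theta>0$ and $\mathcal A[1]$ on $\theta<0$ gives a real variation on the whole line.

### 5.3. Spherical objects and Bridgeland stability

**Corollary 5.4.** *Every spherical object of $\mathcal C$ is isomorphic to $gS_i$ for some $g\in\mathrm{Br}$ and $i\in I_0$.*

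*Proof.* By Theorem 4.4, and since $S_i[n]=\sigma_i^{-n}S_i$, it suffices to treat a spherical module $M$. As $([M],[M])=2$, there is $i$ with $([M],\alpha_i)>0$, and necessarily $i\in I_0$. Suppose that $M\not\cong S_i$. Then $S_i$ is not both a submodule and a quotient of $M$, because $\operatorname{End}M=\mathbb C$. By Lemma 2.1(3), one of $\sigma_i^{\pm1}M$ is a module. Its class is $s_i[M]$, so it has smaller length, and we conclude by induction. ∎

**Corollary 5.5.** *If $\Gamma$ is an extended ADE graph, the space of Bridgeland stability conditions on $\mathcal C$ with the support property is connected.*

*Proof.* Let $\delta$ be the minimal imaginary root. By the deformation theorem [B1], each component contains some $(Z,\mathcal P)$ with $Z(\delta)\ne0$. The class $x$ of a stable object satisfies $(x,x)\le2$, so these classes lie in finitely many cosets of $\mathbb Z\delta$. Their phases can therefore accumulate only in the directions $\pm Z(\delta)$.

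After a rotation, all phases stay a fixed distance from $\mathbb Z$. By the support property, $\operatorname{Im}Z$ is then bounded below by a positive constant on the nonzero objects of $\mathcal P(0,1]$. This heart has finite length, so it equals $g\mathcal A[n]$ by Corollary 4.5.

The stability conditions with a given finite length heart form a connected set. The sets for $g\mathcal A$ and for its simple tilts $g\sigma_i^{\pm1}\mathcal A$ lie in the same component [B2, §3], and shifts are rotations. So $(Z,\mathcal P)$ lies in the component of $\mathcal A$. ∎

## References

[ABM] R. Anno, R. Bezrukavnikov, I. Mirković, *Stability conditions for Slodowy slices and real variations of stability*, Mosc. Math. J. 15 (2015).

[BDL] A. Bapat, A. Deopurkar, A. Licata, *Spherical objects and stability conditions on 2-CY quiver categories*, Math. Z. 303 (2023).

[BKT] P. Baumann, J. Kamnitzer, P. Tingley, *Affine Mirković–Vilonen polytopes*, Publ. Math. IHÉS 120 (2014).

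[BT] C. Brav, H. Thomas, *Braid groups and Kleinian singularities*, Math. Ann. 351 (2011).

[B1] T. Bridgeland, *Stability conditions on triangulated categories*, Ann. of Math. 166 (2007).

[B2] T. Bridgeland, *Stability conditions and Kleinian singularities*, Int. Math. Res. Not. (2009).

[BS] E. Brieskorn, K. Saito, *Artin-Gruppen und Coxeter-Gruppen*, Invent. Math. 17 (1972).

[CK] W. Crawley-Boevey, Y. Kimura, *On deformed preprojective algebras*, J. Pure Appl. Algebra 226 (2022).

[HRS] D. Happel, I. Reiten, S. Smalø, *Tilting in abelian categories and quasitilted algebras*, Mem. Amer. Math. Soc. 120 (1996).

[HW1] W. Hara, M. Wemyss, *Spherical objects in dimensions two and three*, arXiv:2205.11552.

[HW2] W. Hara, M. Wemyss, *Spherical and semibrick classifications*, arXiv:2509.02009.

[IU] A. Ishii, H. Uehara, *Autoequivalences of derived categories on the minimal resolutions of $A_n$-singularities on surfaces*, J. Differential Geom. 71 (2005).

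[IUU] A. Ishii, K. Ueda, H. Uehara, *Stability conditions on $A_n$-singularities*, J. Differential Geom. 84 (2010).

[Ka] V. Kac, *Infinite-dimensional Lie algebras*, 3rd ed., Cambridge University Press, 1990.

[Ke] B. Keller, *Calabi–Yau triangulated categories*, in Trends in representation theory of algebras and related topics, EMS, 2008.

[Le] S. Lewis, *Real variations of stability on K3 categories*, arXiv:2407.07621.

[O1] OpenAI, *Harmonic heights and the Artin $K(\pi,1)$ conjecture*, preprint, 2026, github.com/openai/math.

[O2] OpenAI, *Parabolic intersections in Artin groups*, preprint, 2026, github.com/openai/math.

[ST] P. Seidel, R. Thomas, *Braid group actions on derived categories of coherent sheaves*, Duke Math. J. 108 (2001).

[vdL] H. van der Lek, *The homotopy type of complex hyperplane complements*, thesis, Nijmegen, 1983.
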